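\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\Zpb}{\overline{\mathbb{Z}}_p}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Dcris}{D_{\mathrm{cris}}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
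\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\title{On the $p$-adic closure of the infinite fern}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Modular points are Zariski dense in many Galois deformation spaces, by the infinite fern argument of Gouv\^ea and Mazur. Chenevier \cite{Che11} asked what can be said about their closure in the $p$-adic topology. We prove that the $\Zp$-valued modular points of level prime to $p$, and with them the infinite fern, are nowhere dense among the $\Zp$-valued representations. We also prove that, for every $n\ge2$, the crystalline representations $G_{\Qp}\to\GL_n(\Zp)$ are nowhere dense. There is no hypothesis on $p$ or on the residual representation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $S$ be a finite set of primes containing $p$. For a profinite group $\Pi$, let $X_n(\Pi)$ be the set of continuous homomorphisms $\Pi\to\GL_n(\Zp)$, with the topology of uniform convergence. We call a point of $X_2(G_{\Q,S})$ \emph{modular} if it is isomorphic over $\Qpb$ to a Tate twist of the representation $\rho_f$ attached to a cuspidal newform $f$ of weight at least $2$ and level prime to $p$.

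Gouv\^ea and Mazur \cite{GM,Maz} observed that Coleman families cross at modular points and that each family contains a dense set of further crossings. The resulting configuration is the infinite fern. They used it to prove that modular points are Zariski dense in unobstructed deformation spaces, and B\"ockle \cite{Boe} extended this to many obstructed ones. The local counterpart is the Zariski density of crystalline representations. It is due to Colmez and Kisin in dimension two \cite{Col,Kis10}, to Chenevier for many components in every dimension \cite{Che13}, and to B\"ockle, Iyengar and Pa\v{s}k\=unas in general \cite{BIP}.

In the questions that open \cite{Che11}, Chenevier asks about the closure of the geometric points, and of those among them that are crystalline at $p$, for the $p$-adic topology as well as for the Zariski topology. The basic issue is whether density survives in the $p$-adic topology, at least on some open set. If the coefficient field is larger than $\Qp$ it does not, for a trivial reason: a limit of crystalline representations has its Sen weights in $\Zp$. For $\Zp$-valued points, which are the ones considered in \cite{GM,Maz}, this obstruction disappears, because every point near a modular point has its Sen weights in $\Zp$. Our main result decides this case.

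\begin{theorem}\label{global}
The modular points are nowhere dense in $X_2(G_{\Q,S})$.
\end{theorem}

The same method applies to local representations of any dimension.

\begin{theorem}\label{local}
For $n\ge2$, the crystalline points are nowhere dense in $X_n(G_{\Qp})$.
\end{theorem}

For $n=1$ the closure of the crystalline points is open, so the condition on $n$ is necessary. If $\overline\rho$ is absolutely irreducible, the set of $\Zp$-points of Mazur's universal deformation space is the quotient of an open subset of $X_n(\Pi)$ by conjugation. The quotient map is open, so both theorems hold for those spaces too.

The fern itself lies in the Sen-null locus $X^0\subset X_2(G_{\Q,S})$, where one Sen weight is zero. By a \emph{modular arc} we mean the image of a continuous map from a disc in $\Zp$ to $X^0$ whose values at a dense set of integers $k\ge2$ come from cuspidal eigenforms of weight $k$, of level $\Gamma_1(N)\cap\Gamma_0(p)$ with $p\nmid N$, and of a fixed slope. The infinite fern is the union of the modular arcs.

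\begin{corollary}\label{fern}
The infinite fern is nowhere dense in $X^0$.
\end{corollary}

The open sets that we construct are not filled by passing to overconvergent forms of finite slope, or by allowing arbitrary coefficient fields.

\begin{theorem}\label{holes}
Let $\rho\in X_n(\Pi)$ be either a modular point, with $\Pi=G_{\Q,S}$, or a crystalline point with distinct Hodge--Tate weights and $\Hom_\Pi(\rho,\rho(1))=0$, with $\Pi=G_{\Qp}$. Suppose that $\rho|_{G_{\Qp}}\otimes\Qp$ is not a direct sum of characters. Then every neighbourhood of $\rho$ contains a nonempty open set $U\subset X_n(\Pi)$ such that
\begin{enumerate}
\item no point of $U$ is trianguline at $p$;
\item no point of $U$ is a uniform limit of representations $\Pi\to\GL_n(\Zpb)$ that are crystalline at $p$.
\end{enumerate}
\end{theorem}

All the difficulty comes from unbounded weights, since Berger \cite{Ber04} proved that a limit of crystalline representations of bounded weights is crystalline. For unbounded weights, Coleman and Stein \cite{CS} showed that some classical forms of infinite slope are limits of forms of finite slope. They also used Hatada's congruences to find one that is not. Khare \cite{Kha} studied limits in which the set $S$ is allowed to grow.

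The proof uses the $p$-adic differential equation that Berger \cite{Ber02} attaches to a Galois representation. Our obstruction is a variant of the classical fact, basic to the theory of $p$-adic exponents of Robba and Christol--Mebkhout, that $T^\alpha$ converges on a full generic disc only if $\alpha\in\Zp$; see \cite[Chapters 9 and 13]{Ked}. We show that near a crystalline point one can make the exponents on an annulus irrational while the Sen weights stay in $\Zp$. An outline is given in Section \ref{sketch}.

\begin{remark}
Chenevier's question is open-ended. We show that the closure of the $\Zp$-valued points in question has no interior, but we do not describe it. We also do not treat geometric points of arbitrary ramification at $p$.
\end{remark}

\subsection{Structure of the paper}
In Section \ref{background} we fix notation, state the results we quote and define the residue of a deformation. The results above are proved in Section \ref{proofs}, apart from two elementary statements. The first concerns spaces of matrices over $\Qp$ and is proved in Section \ref{matrices}. The second is an estimate for differential equations on a circle and is proved in Section \ref{exponents}.

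\section{Notation and background}\label{background}

Write $G=G_{\Qp}$ and let $\chi$ be the cyclotomic character. Let $\zeta_m$ be a primitive $p^m$-th root of unity, and put $K_m=\Qp(\zeta_m)$ and $r_m=|\zeta_m-1|$. Vectors and matrices carry the maximum norm. The group $\Pi$ is either $G$ or $G_{\Q,S}$, and $\ad\rho$ always has coefficients in $\Qp$.

\subsection{Spaces of representations}\label{spaces}

By a \emph{family} we mean a continuous representation of $\Pi$ into $\GL_n(\Qp\langle s_1,\dots,s_d\rangle)$. We write $\rho_s$ for its value at $s\in\Zpb^d$. Differentiating at $0$ in a direction $v\in\Qp^d$ and restricting to $G$ gives a class $c_v\in H^1(G,\ad\rho_0)$.

Suppose that $\rho\in X_n(\Pi)$ satisfies $H^2(\Pi,\ad\rho)=0$. Then the rigid generic fibre of the framed deformation ring is smooth at $\rho$, and its tangent space is the space of $1$-cocycles; see \cite[Section 2.3]{Kis09}. So $\rho$ has a neighbourhood in this rigid space that is a polydisc. This gives a family with $\rho_0=\rho$, which we call a \emph{chart} at $\rho$. It identifies $\Zp^d$ with an open subset of $X_n(\Pi)$, and $\Zpb^d$ with an open set of representations into $\GL_n(\Zpb)$.

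Let $V$ be a crystalline representation of $G$ of dimension $n$ over $\Qp$. Put
\[
\Delta=\Dcris(V),\qquad \fg=\End\Delta,\qquad \Phi(Y)=\varphi Y\varphi^{-1}\quad(Y\in\fg).
\]
Then $\Fil^0\fg$ is the stabilizer of the Hodge filtration. Let $H^1_{/f}(V)$ be the quotient of $H^1(G,\End V)$ by the subspace $H^1_f$ of crystalline deformations. The local Euler characteristic formula and \cite[Corollary 3.8.4]{BK} give
\begin{equation}\label{dimension}
\dim H^1_{/f}(V)=\dim\Fil^0\fg+\dim H^2(G,\End V)\ \ge\ \frac{n(n+1)}2 .
\end{equation}
The inequality is strict if $V$ has a repeated Hodge--Tate weight.

\begin{definition}
A point $\rho\in X_n(\Pi)$ is \emph{good} if $H^2(\Pi,\ad\rho)=0$, the representation $V=\rho|_G\otimes\Qp$ is crystalline, and $H^1(\Pi,\ad\rho)\to H^1_{/f}(V)$ is surjective.
\end{definition}

The global input is the following case of \cite[Theorems B and 5.4]{NT}.

\begin{theorem}[Newton--Thorne]\label{selmer}
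Let $f$ be a cuspidal newform of weight at least $2$ that does not have complex multiplication by a subfield of $\Q(\mu_{p^\infty})$. Then $H^1_f(\Q,\ad\rho_f)=0$.
\end{theorem}

\subsection{$(\varphi,\Gamma)$-modules}\label{phigamma}

Let $\cR^r$ be the ring of analytic functions over $\Qp$ on $r\le|T|<1$, and let $\cR=\bigcup_r\cR^r$. Here $r$ is always taken close to $1$, and a subscript $E$ denotes extension of scalars to a finite extension $E$ of $\Qp$. Put $t=\log(1+T)$. The ring $\cR$ carries the usual actions of $\varphi$ and $\Gamma=\Zp^\times$. The normalized trace $\psi$ is a left inverse of $\varphi$ and maps $\cR^{r^{1/p}}$ to $\cR^r$.

Let $D(V)$ be the $(\varphi,\Gamma)$-module over $\cR$ of a representation $V$. Differentiating the action of $\Gamma$ gives an operator $\nabla$ on $D(V)$ over the derivation $t(1+T)\frac d{dT}$. It commutes with $\varphi$ and $\Gamma$. We use the following results of \cite{Ber02,Ber08}.

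\begin{theorem}[Berger]\label{berger}
We have $\Dcris(V)=D(V)[1/t]^\Gamma$. If $V$ is crystalline, then
\[
D(V)[1/t]=\cR[1/t]\otimes\Dcris(V).
\]
In that case, for $y\in D(V)$ and all large $m$, the expansion $y=\sum_iy_it^i$ at the point $T=\zeta_m-1$ satisfies $y_i\in K_m\otimes\varphi^m(\Fil^{-i}\Dcris(V))$.
\end{theorem}

We call $V$ \emph{trianguline} if, after extension of scalars to some $E$, the module $D(V)$ has a full flag of saturated $(\varphi,\Gamma)$-submodules $D_j$. Each line $\bigwedge^jD_j$ then has a generator $e_j$ with
\begin{equation}\label{eigen}
\varphi e_j=\lambda_je_j,\qquad \nabla e_j=w_je_j,
\end{equation}
where $\lambda_j\in E^\times$ and $w_j$ is a sum of $j$ Sen weights. Our convention is that $\chi$ has weight $1$. Crystalline representations are trianguline. For these facts see \cite[Sections 2.3 and 2.4]{BCh}.

\subsection{Families}

We need the following; see \cite{BC} and \cite[Lemma 2.2.14, Theorem 2.2.17]{KPX}.

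\begin{theorem}[Berger--Colmez]\label{families}
For a family of representations of $G$ there are an $r<1$ and a vector bundle $D^r$ on the product of the polydisc with $\{r\le|T|<1\}$. It has an action of $\Gamma$, the associated operator $\nabla$, and a compatible isomorphism from $\varphi^*D^r$ to the restriction of $D^r$ to $|T|\ge r^{1/p}$. Its base change to a finite $\Qp$-algebra is a model of the $(\varphi,\Gamma)$-module of the corresponding representation. Moreover, the Sen polynomial of $\rho_s$ is analytic in $s$.
\end{theorem}

\subsection{The residue of a deformation}\label{residue}

Let $V$ be crystalline, let $c\in H^1(G,\End V)$, and let $V_c$ be the corresponding deformation to $\Qp[\varepsilon]/(\varepsilon^2)$. Choose an $\cR$-linear splitting $D(V_c)=D(V)\oplus\varepsilon D(V)$. The operators on $D(V_c)$ take the form
\[
(1+\varepsilon u)\varphi,\qquad(1+\varepsilon u_\gamma)\gamma\quad(\gamma\in\Gamma),\qquad\nabla+\varepsilon b,
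\]
with $u,u_\gamma,b\in D(\End V)\subset\cR[1/t]\otimes\fg$. Consider the $\fg$-valued differential form $\omega=b\,dt/t$. The third operator commutes with the first two, and $dt/t$ is fixed by $\varphi$ and $\Gamma$. Hence
\begin{equation}\label{commute}
\varphi(\omega)-\omega=du,\qquad\gamma(\omega)-\omega=du_\gamma .
\end{equation}
Here $\varphi$ acts on $\fg$ through $\Phi$, and $\Gamma$ acts trivially on $\fg$. A change of splitting changes $\omega$ by an exact form. The function $t$ has no zeros on the open annulus $\cA_m=\{r_{m-1}<|T|<r_m\}$.

\begin{definition}
For large $m$, let $A_m(c)\in\fg$ be the coefficient of $dT/T$ in the Laurent expansion of $\omega$ on $\cA_m$.
\end{definition}

The map $A_m$ is linear. As $H^1(G,\End V)$ is finite-dimensional, the meaning of ``large'' can be chosen independently of $c$.

\subsection{Sketch of the proof}\label{sketch}

Let $\rho$ be a good point, and fix a circle inside one of the annuli $\cA_m$. The differential equation of $\rho$ is trivial on this circle. Now move away from $\rho$ by a small amount $a\in\Qp$ in a direction $c$. In a suitable basis the equation becomes
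\[
T\frac{dx}{dT}+aA_m(c)\,x=0,
\]
up to an error that is small compared with $|a|$. If $A_m(c)$ has an eigenvalue outside $\Qp$, one exponent of this equation lies at distance comparable to $|a|$ from $\Zp$. The error is too small to change that, so the new representation is not crystalline.

It remains to find such a direction. Crossing the circle $|T|=r_m$ changes the residue by a trace from $K_m$, and this trace preserves the Hodge filtration, up to a power of Frobenius. The same change can be computed from \eqref{commute}. Comparing the two answers constrains the image $\fa$ of $A_m$, which has dimension at least $n(n+1)/2$. If all elements of $\fa$ had rational eigenvalues, then $\fa^\perp$ would be isotropic for the trace form. This forces Frobenius to preserve the Hodge filtration, which happens only for sums of characters.

\section{Proofs of the main results}\label{proofs}

We first reduce both theorems to a statement about good points.

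\begin{lemma}\label{reduction}
Modular points are good. Every crystalline point of $X_n(G)$ is a limit of good points.
\end{lemma}

\begin{proof}
Let $\rho$ be a Tate twist of $\rho_f$. The level of $f$ is prime to $p$, so a field of complex multiplication would be unramified at $p$. Hence Theorem \ref{selmer} applies. The local components of $f$ are generic, so local-global compatibility gives $H^0(\Q_\ell,\ad\rho(1))=0$ for every prime $\ell$. For $\ell\ne p$ it follows that all local classes are unramified. For $\ell=p$ it follows from \eqref{dimension} that $\dim H^1_{/f}(V)=3$. Thus $H^1(G_{\Q,S},\ad\rho)$ injects into the three-dimensional space $H^1_{/f}(V)$. Since $\rho$ is odd and absolutely irreducible, the global Euler characteristic formula gives
\[
\dim H^1(G_{\Q,S},\ad\rho)=3+\dim H^2(G_{\Q,S},\ad\rho).
\]
So $H^2$ vanishes and the injection is an isomorphism.

Now let $\rho\in X_n(G)$ be crystalline. By \cite[Theorems 2.5.5 and 3.3.8]{Kis08}, the crystalline lifts of its reduction with the same weights form a smooth closed subspace $Z$ of the framed generic fibre. The points of $Z$ in a finite $\Qp$-algebra are exactly the crystalline lifts of this Hodge type, and $\Dcris$ is a vector bundle with Frobenius on $Z$. Let $R$ be the resultant of the characteristic polynomials of $\varphi$ and $p\varphi$, an analytic function on $Z$. At a $\Qp$-point $\rho'$ with $R\ne0$ we have $\Hom_G(\rho',\rho'(1))=0$, so $\rho'$ is good by local duality.

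It is enough to show that $R$ is not identically zero near $\rho$. Choose $\varphi'\in\fg$ whose resultant is nonzero. Give $\Delta\otimes\Qp[\varepsilon]/(\varepsilon^N)$ the constant filtration and the Frobenius $\varphi+\varepsilon(\varphi'-\varphi)$. This module is a successive extension of copies of $\Delta$. It is therefore admissible, and it defines a point of $Z$ supported at $\rho$. The value of $R$ there is the reduction of a fixed nonzero polynomial in $\varepsilon$, so it is nonzero for large $N$.
\end{proof}

Next we study the residues of Section \ref{residue}.

\begin{proposition}\label{residues}
Let $V$ be crystalline and let $m$ be large. Then $\ker A_m=H^1_f$, and for all $c$
\[
A_{m+1}(c)=p\Phi A_m(c),\qquad(p\Phi-1)A_m(c)\in\Phi^m(\Fil^0\fg).
\]
\end{proposition}

\begin{proof}
The map $T\mapsto(1+T)^p-1$ sends $\cA_{m+1}$ to $\cA_m$, and the pullback of $dT/T$ has residue $p$. Taking residues on $\cA_{m+1}$ in \eqref{commute} gives the first formula.

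By the residue theorem, $A_{m+1}(c)-A_m(c)$ is the sum of the residues of $\omega$ at the zeros of $t$ on $|T|=r_m$. These zeros are the Galois conjugates of $\zeta_m-1$, and $\omega$ is defined over $\Qp$. If $\beta_m\in K_m\otimes\fg$ denotes the residue at $\zeta_m-1$, we get
\begin{equation}\label{trace}
A_{m+1}(c)-A_m(c)=\operatorname{Tr}_{K_m/\Qp}\beta_m .
\end{equation}
As $t$ is a local parameter at $\zeta_m-1$, the residue $\beta_m$ is the constant term in the expansion of $b$. It lies in $K_m\otimes\Phi^m(\Fil^0\fg)$ by Theorem \ref{berger} applied to $\End V$. This proves the second formula.

If $c\in H^1_f$, a basis of $\Delta$ lifts to horizontal sections of $D(V_c)[1/t]$. Then $\omega$ is exact and $A_m(c)=0$.

Conversely, suppose that $A_m(c)=0$. By the first formula the same holds for all larger $m$. The second equation in \eqref{commute} shows that the residues of $\omega$ at the conjugates of $\zeta_m-1$ are all equal. Hence $\beta_m\in\fg$, and \eqref{trace} gives $\beta_m=0$ for all large $m$.

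We claim that $\omega$ is exact over $\cR[1/t]$. Write $\omega=h\,t^{-k}dt$ with $h\in\cR\otimes\fg$. If $k\ge2$, subtracting $d(h\,t^{1-k})/(1-k)$ lowers $k$ and changes no residue. If $k=1$, the vanishing of the $\beta_m$ means that $t$ divides $h$ in $\cR$. We are left with a form over $\cR$ of residue zero, and such a form is exact.

After inverting $t$ we can therefore choose the splitting so that $b=0$. Then \eqref{commute} gives $u_\gamma\in\fg$. The map $\gamma\mapsto u_\gamma$ is a continuous homomorphism $\Gamma\to\fg$ with derivative $b=0$, so it vanishes. Thus $D(V_c)[1/t]^\Gamma$ has dimension $2n$, and $V_c$ is crystalline.
\end{proof}

In particular, whether $A_m(c)$ has an eigenvalue outside $\Qp$ does not depend on $m$. If it has one, we call $c$ \emph{irrational}. This property depends only on the image of $c$ in $H^1_{/f}(V)$. To find irrational classes we use the following fact, which is proved in Section \ref{matrices}. Orthogonal complements are taken for the form $\tr(YY')$.

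\begin{proposition}\label{split}
Let $\fa\subset M_n(\Qp)$ be a subspace such that every eigenvalue of every element of $\fa$ lies in $\Qp$. Then $\dim\fa\le n(n+1)/2$. If equality holds, then $\fa^\perp\subset\fa$.
\end{proposition}

\begin{corollary}\label{irrational}
Let $V$ be crystalline. If $H^1(G,\End V)$ contains no irrational class, then $V$ is a direct sum of characters with distinct Hodge--Tate weights.
\end{corollary}

\begin{proof}
Let $\fa$ be the image of $A_m$. It is isomorphic to $H^1_{/f}(V)$ by Proposition \ref{residues}. By \eqref{dimension} and Proposition \ref{split}, the weights are distinct and $\fa^\perp\subset\fa$.

Let $F$ be a step of the flag $\varphi^m(\Fil^\bullet\Delta)$. Take $v\in F$ and $f\in(\Delta/F)^*$, and let $Y=v\otimes f\in\fg$. Then $Y$ is orthogonal to $\Phi^m(\Fil^0\fg)$, because this space stabilizes $F$. By Proposition \ref{residues}, the element $Y'=p\Phi^{-1}Y-Y$ lies in $\fa^\perp$. Since $Y^2=0$, we obtain
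\[
0=\tr(Y'^2)=-2p\,f(\varphi v)\,f(\varphi^{-1}v).
\]
This is a polynomial identity in $(v,f)$, so one of the two factors vanishes identically. In both cases $\varphi F=F$. Hence $\varphi$ preserves the Hodge filtration.

Let $h_1<\dots<h_n$ be the jumps of this filtration, and let $\alpha_i$ be the slope of $\varphi$ on the $h_i$-th graded piece. Weak admissibility, applied to $\Fil^{h_j}\Delta$, gives $\sum_{i\ge j}\alpha_i\ge\sum_{i\ge j}h_i$. The opposite inequality holds because the Newton polygon lies above the Hodge polygon and has the same endpoints. So $\alpha_i=h_i$ for all $i$. Therefore $\Delta$ is a sum of eigenlines $\Delta_i$ of distinct slopes $h_i$, and $\Fil^{h_j}\Delta=\bigoplus_{i\ge j}\Delta_i$. This decomposes $\Delta$ into admissible modules of rank one.
\end{proof}

We now turn to the differential equation. Fix $r_0\in p^{\Q}$ with $r_0<1$, let $B$ be the ring of analytic functions on the circle $|T|=r_0$, and put $\vartheta=T\frac d{dT}$. The norm $|\sum a_iT^i|=\max|a_i|r_0^i$ on $B_E$ is multiplicative. Matrices act on exterior powers as derivations. We say that nonzero vectors $x_j\in\bigwedge^jB_E^n$, for $1\le j\le n$, \emph{form a flag} if they are the Pl\"ucker vectors of a full flag over the fraction field of $B_E$. The next lemma is proved in Section \ref{exponents}.

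\begin{lemma}\label{ode}
Suppose that $A\in M_n(\Qp)$ has an eigenvalue outside $\Qp$. There is a $\delta>0$, depending only on $A$, with the following property. Let $a\in\Qp^\times$ and $M\in M_n(B_E)$ satisfy $|M-aA|\le\delta|a|$. Then there are no vectors $x_1,\dots,x_n$ that form a flag and satisfy
\[
|\vartheta x_j+Mx_j|\le\delta\,|a|\,|x_j|\qquad(1\le j\le n).
\]
\end{lemma}

With this lemma we can show that an irrational direction is surrounded by a cone without crystalline points.

\begin{theorem}\label{cone}
Consider a family of representations of $G$ such that $\rho_0$ is crystalline. Let $v\in\Zp^d$ be such that $c_v$ is irrational. Then there is an $\eta\in(0,1)$ such that, whenever
\[
a\in\Qp,\qquad0<|a|\le\eta,\qquad s\in\Zpb^d,\qquad|s-av|\le\eta|a|,
\]
the representation $\rho_s$ is not trianguline with Sen weights in $\Zp$. In particular it is not crystalline.
\end{theorem}

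\begin{proof}
Take $r$ and $D^r$ from Theorem \ref{families}. Choose a large $m$ with $r_{m-1}>r$, and choose $r_0$ with $r_{m-1}<r_0<r_m$. Then $t$ is a unit of $B$. Fix a basis of $\Delta=\Dcris(\rho_0)$, put $A=A_m(c_v)$, and let $\delta$ be given by Lemma \ref{ode}.

The restriction of $D^r$ to the circle is a finite projective module over $B\langle s_1,\dots,s_d\rangle$. Its fibre at $s=0$ is $B\otimes\Delta$. Lift the basis of $\Delta$ to this module. By Nakayama's lemma the lifts form a basis after inverting an element of $1+(s_1,\dots,s_d)$, and hence over a smaller polydisc. In this basis
\[
\frac T{t(1+T)}\nabla=\vartheta+M(s),\qquad M(s)=\sum_is_iM_i+O(|s|^2),\qquad M_i\in M_n(B).
\]
Let $N_i\in M_n(\Qp)$ be the constant term of the Laurent series $M_i$. The form $\sum_iv_iM_i\,dT/T$ differs from the form $\omega$ of $c_v$ by an exact form, so $\sum_iv_iN_i=A$.

Choose matrices $C_i$ of Laurent polynomials with $|M_i+\vartheta C_i-N_i|\le\delta$. Changing the basis by $1+\sum_is_iC_i$ replaces $M_i$ by $M_i+\vartheta C_i$. After this change we have $|M(s)-\sum_is_iN_i|\le\delta|s|$ for all small $s$. So if $\eta$ is small enough, every pair $(a,s)$ as in the statement satisfies
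\begin{equation}\label{close}
|M(s)-aA|\le\delta|a|.
\end{equation}

Suppose that such a $\rho_s$ is trianguline over $E$ with Sen weights in $\Zp$, and take $e_j$ as in \eqref{eigen}. We first check that $e_j$ converges on our circle. The fibre of $\bigwedge^jD^r$ at $s$ is free over $\cR^r_E$. In a basis of it, Frobenius has a matrix $P$ that is invertible over $\cR_E^{r^{1/p}}$. The coordinate vector $y$ of $e_j$ satisfies $P\varphi(y)=\lambda_jy$, so
\[
y=\psi(\lambda_jP^{-1}y).
\]
If $y$ converges for $|T|\ge r^{1/p^k}$ with $k\ge1$, this shows that it converges for $|T|\ge r^{1/p^{k-1}}$. By induction $y$ has entries in $\cR^r_E$. The maps from $\cR^r_E$ to $\cR_E$ and to $B_E$ are injective. Hence the restrictions of the $e_j$ to the circle are nonzero and satisfy the Pl\"ucker and incidence relations, which means that they form a flag.

For $k_j\in\mathbb{Z}$ put $x_j=t^{-k_j}e_j$. These vectors form the same flag, and
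\[
\vartheta x_j+M(s)x_j=(w_j-k_j)\frac T{t(1+T)}\,x_j .
\]
Since $w_j\in\Zp$, we can make $|w_j-k_j|$ as small as we wish. Together with \eqref{close}, this contradicts Lemma \ref{ode}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{global} and \ref{local}]
By Lemma \ref{reduction} it suffices to show that the good points are nowhere dense in $X_n(\Pi)$ when $n\ge2$. Suppose that they are dense in a nonempty open set $U$.

Let $\rho\in U$ be good, put $V=\rho|_G\otimes\Qp$, and take a chart at $\rho$. The map $v\mapsto c_v$ is surjective onto $H^1_{/f}(V)$. If there were an irrational class, some $v\in\Zp^d$ would have $c_v$ irrational. Theorem \ref{cone} with $a$ small would then give a ball in $U$ with no good points. So there is no irrational class, and by Corollary \ref{irrational} the representation $V$ is a sum of characters with distinct weights.

This holds for every good point of $U$. By density, every point of $U$ has abelian image on $G$. Fix again a good $\rho\in U$ and a chart at $\rho$. The first-order deformations $V_{c_v}$ then have abelian image. The characters in $V$ restrict on inertia to distinct powers of $\chi$, so some $g\in G$ has distinct eigenvalues on $V$. The eigenspaces of $g$ split each $V_{c_v}$ into a sum of characters. Thus all the $c_v$ lie in $H^1(G,\Qp)^n$, whose image in $H^1_{/f}(V)$ has dimension $n$. As $n<n(n+1)/2$, this contradicts \eqref{dimension}.
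\end{proof}

\begin{proof}[Proof of Theorem \ref{holes}]
The point $\rho$ is good, by Lemma \ref{reduction} in the first case and by local duality in the second. Take a chart at $\rho$. By Corollary \ref{irrational} there is a $v\in\Zp^d$ with $c_v$ irrational. Let $U$ be the set of $s\in\Zp^d$ with $|s-av|\le\eta|a|$, where $\eta$ is as in Theorem \ref{cone} and $a\ne0$ is small. The Sen polynomial of $\rho$ has simple roots in $\mathbb{Z}$. By Hensel's lemma, the points of $U$ have their Sen weights in $\Zp$ once $a$ is small enough, and (1) follows. The same inequality defines an open neighbourhood of $U$ among the representations into $\GL_n(\Zpb)$. It contains no point that is crystalline at $p$, which gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{fern}]
A $p$-new form of weight $k$ and level $\Gamma_1(N)\cap\Gamma_0(p)$ has slope $(k-2)/2$. So the forms on a modular arc are $p$-old for all but at most one $k$, and the fern lies in the closure of the untwisted modular points. Suppose that these are dense in a nonempty open subset $U^0$ of $X^0$, and let $\rho\in U^0$ be one of them.

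Every $\rho'\in X_2(G_{\Q,S})$ near $\rho$ has a unique Sen weight $w(\rho')\in2\Zp$ near $0$, and it depends continuously on $\rho'$. Let $\langle\chi\rangle=\exp\log\chi$. For $\rho'$ close enough to $\rho$, the twist $\rho'\otimes\langle\chi\rangle^{-w(\rho')}$ lies in $U^0$. Moreover $\langle\chi\rangle^{w(\rho')}$ is a limit of integer powers of $\chi$. Hence the modular points are dense in a neighbourhood of $\rho$, contrary to Theorem \ref{global}.
\end{proof}

\section{Spaces of matrices with eigenvalues in $\Qp$}\label{matrices}

Here we prove Proposition \ref{split}. Spaces of triangularizable matrices over general fields are studied by de Seguins Pazzis \cite{dSP}. We give a direct argument over $\Qp$, which goes through the property L of Motzkin and Taussky \cite{MT}.

\begin{proof}[Proof of Proposition \ref{split}]
The hypothesis on $\fa$ is invariant under conjugation, and it defines a closed subset of the Grassmannian for the $p$-adic topology. Choose integers $m_i$ such that the differences $m_i-m_j$, for $i\ne j$, are nonzero and distinct. As $z\in\Qp^\times$ tends to $0$, the conjugates of $\fa$ by $\diag(z^{m_i})$ converge to a subspace $\fa_0$ that is stable under this one-parameter group. So $\fa_0$ is spanned by diagonal matrices and by some of the elementary matrices $E_{ij}$. It cannot contain both $E_{ij}$ and $E_{ji}$ with $i\neq j$, because $E_{ij}+pE_{ji}$ has the eigenvalue $\sqrt p$. This proves the bound. If equality holds, as we now assume, then $\fa_0$ contains all diagonal matrices.

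Choose $P_0=\diag(a_i)$ and $Q_0=\diag(b_i)$ such that the $a_i$ are distinct, the $b_i$ are distinct, and the numbers $z_{ij}=(a_j-a_i)/(b_i-b_j)$, for $i<j$, are distinct. After replacing $\fa$ by a conjugate, there is a nonempty open set of pairs $(P,Q)\in\fa^2$ that are as close to $(P_0,Q_0)$ as we wish. We claim that for such a pair the eigenvalues of $P+zQ$ are polynomials in $z$ of degree at most one.

Let $\mathcal{D}(z)$ be the discriminant of the characteristic polynomial of $P+zQ$. It has degree $n(n-1)$ and is close to $\prod_{i<j}(b_i-b_j)^2(z-z_{ij})^2$. By Hensel's lemma
\[
\mathcal{D}=\kappa\prod_{i<j}q_{ij},\qquad q_{ij}(z)=(z-z'_{ij})^2+\epsilon_{ij},
\]
where $\kappa,z'_{ij},\epsilon_{ij}\in\Qp$ are close to $\prod(b_i-b_j)^2$, $z_{ij}$ and $0$ respectively. On a fixed disc around $z_{ij}$ in $\Qp$, the values of $\mathcal{D}/q_{ij}$ are close to a fixed nonzero square, so they are nonzero squares. The values of $\mathcal{D}$ on $\Qp$ are squares by hypothesis. Hence $q_{ij}$ takes only square values on that disc.

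Fix $u\in\Qp$ such that $1+u^2$ is not a square. It exists, since otherwise every sum of squares, including $p$, would be a square. Evaluating $q_{ij}$ at $z'_{ij}$ shows that $\epsilon_{ij}=y^2$ with $y\in\Qp$. As $y$ is small, the point $z'_{ij}+uy$ lies in the disc, and the value of $q_{ij}$ there is $y^2(1+u^2)$. This forces $y=0$. So $\mathcal{D}$ is a square in $\Qpb[z]$.

Consider the splitting field of the characteristic polynomial over $\Qpb(z)$. Its Galois group consists of even permutations. At $z=z'_{ij}$ there are $n-2$ simple eigenvalues, so inertia is contained in a group generated by a transposition, and is therefore trivial. At the other finite points the discriminant is nonzero. The extension is unramified at infinity because $Q$ has distinct eigenvalues. Since $\mathbb{P}^1$ has no nontrivial connected unramified cover over $\Qpb$, the eigenvalues lie in $\Qpb(z)$. They are integral over $\Qpb[z]$ and have at most a simple pole at infinity. This proves the claim.

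Now fix $P$. Its eigenvalues are distinct, and we let $\pi_1,\dots,\pi_n$ be its spectral projectors. Differentiating at $z=0$ shows that the eigenvalues of $P+zQ$ are $\tr(\pi_iP)+z\tr(\pi_iQ)$. It follows that
\[
\tr(Q^2)=\sum_{i=1}^n\tr(\pi_iQ)^2
\]
for $Q$ in a nonempty open subset of $\fa$, and therefore for all $Q\in\fa$. So the trace form has rank at most $n$ on $\fa$. Its radical $\fa\cap\fa^\perp$ then has dimension at least $n(n-1)/2=\dim\fa^\perp$, which gives $\fa^\perp\subset\fa$.
\end{proof}

\begin{remark}
The second assertion is false over $\mathbb{R}$, as the symmetric matrices show. The proof uses that a sum of two squares in $\Qp$ need not be a square.
\end{remark}

\section{Differential equations with an irrational exponent}\label{exponents}

It remains to prove Lemma \ref{ode}. We construct a nonzero semisimple matrix that is forced to be almost nilpotent.

\begin{proof}[Proof of Lemma \ref{ode}]
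Choose a $\Qp$-linear map $\lambda:\Qpb\to\Qp$ that vanishes on $\Qp$ but not on every eigenvalue of $A$. Let $H$ be the matrix acting by $\lambda(\alpha)$ on the generalized $\alpha$-eigenspace of $A$, for each $\alpha$. Then $H^n\ne0$. We may enlarge $E$ so that it contains the entries of $H$.

Since $\lambda$ is additive, $H$ acts by $\lambda(\beta)$ on the generalized $\beta$-eigenspace of $A$ in $\bigwedge^j\Qpb^n$. If $\beta\in\Qp$, this scalar is zero. If $\beta\notin\Qp$, then $|u+\beta|$ is bounded below for $u\in\Qp$, so $(u+A)^{-1}$ is bounded on that space uniformly in $u$. Hence there is a constant $C>0$ such that
\begin{equation}\label{resolvent}
|Hy|\le C\,|(u+A)y|\qquad\text{for all }u\in\Qp,\ \ 1\le j\le n,\ \ y\in\textstyle\bigwedge^j\Qpb^n .
\end{equation}
Choose $\delta>0$ with $C\delta\,|H|^{n-1}<|H^n|$.

Suppose that vectors $x_j$ as in the lemma exist. The hypothesis on $M$ gives $|\vartheta x_j+aAx_j|\le\delta|a||x_j|$. If $x_j=\sum_iy_iT^i$, this says that
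\[
\left|\left(\tfrac ia+A\right)y_i\right|r_0^i\le\delta|x_j|\qquad\text{for all }i\in\mathbb{Z}.
\]
As $i/a\in\Qp$, we can apply \eqref{resolvent} to each coefficient, and we get
\begin{equation}\label{almost}
|Hx_j|\le C\delta\,|x_j| .
\end{equation}

Let $\mathcal{O}$ be the valuation ring of the fraction field of $B_E$. By the Iwasawa decomposition, $\mathcal{O}^n$ has a basis $f_1,\dots,f_n$ such that each $x_j$ is proportional to $f_1\wedge\dots\wedge f_j$. Passing to this basis preserves the norms of vectors and matrices. Let $(h_{ik})$ be the matrix of $H$ in it. The coordinates of $H(f_1\wedge\dots\wedge f_j)$ include $h_{11}+\dots+h_{jj}$ and, up to sign, all $h_{ik}$ with $k\le j<i$. By \eqref{almost} and the multiplicativity of the norm, all entries of $(h_{ik})$ on or below the diagonal have norm at most $C\delta$.

Thus $H=N+H'$, where $N$ is strictly upper triangular, $|H'|\le C\delta$, and both $|N|$ and $|H'|$ are at most $|H|$. Since $N^n=0$, expanding $(N+H')^n$ gives $|H^n|\le C\delta\,|H|^{n-1}$. This contradicts the choice of $\delta$.
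\end{proof}

\begin{thebibliography}{BCh09}

\bibitem[BCh09]{BCh} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[Ber02]{Ber02} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).

\bibitem[Ber04]{Ber04} L. Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004).

\bibitem[Ber08]{Ber08} L. Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).

\bibitem[BC08]{BC} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).

\bibitem[BK90]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[B\"oc01]{Boe} G. B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001).

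\bibitem[BIP22]{BIP} G. B\"ockle, A. Iyengar and V. Pa\v{s}k\=unas, \emph{Zariski density of crystalline points}, arXiv:2206.06944.

\bibitem[Che11]{Che11} G. Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011); arXiv:0911.5726.

\bibitem[Che13]{Che13} G. Chenevier, \emph{Sur la densit\'e des repr\'esentations cristallines de $\operatorname{Gal}(\Qpb/\Qp)$}, Math. Ann. 355 (2013); arXiv:1012.2852.

\bibitem[CS04]{CS} R. Coleman and W. Stein, \emph{Approximation of eigenforms of infinite slope by eigenforms of finite slope}, Geometric Aspects of Dwork Theory, de Gruyter, 2004.

\bibitem[Col08]{Col} P. Colmez, \emph{Repr\'esentations triangulines de dimension $2$}, Ast\'erisque 319 (2008).

\bibitem[GM98]{GM} F. Gouv\^ea and B. Mazur, \emph{On the density of modular representations}, Computational Perspectives on Number Theory, AMS/IP Stud. Adv. Math. 7, 1998.

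\bibitem[Ked10]{Ked} K. Kedlaya, \emph{$p$-adic differential equations}, Cambridge University Press, 2010.

\bibitem[KPX14]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Kha02]{Kha} C. Khare, \emph{Limits of residually irreducible $p$-adic Galois representations}, arXiv:math/0210403.

\bibitem[Kis08]{Kis08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Kis09]{Kis09} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Kis10]{Kis10} M. Kisin, \emph{Deformations of $G_{\Qp}$ and $\GL_2(\Qp)$ representations}, Ast\'erisque 330 (2010).

\bibitem[Maz97]{Maz} B. Mazur, \emph{An ``infinite fern'' in the universal deformation space of Galois representations}, Collect. Math. 48 (1997), 155--193.

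\bibitem[MT55]{MT} T. Motzkin and O. Taussky, \emph{Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. 80 (1955).

\bibitem[NT23]{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023); arXiv:1912.11265.

\bibitem[dSP24]{dSP} C. de Seguins Pazzis, \emph{Spaces of triangularizable matrices}, preprint, 2024.

\end{thebibliography}

\end{document}
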